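# Self-avoiding walk is polynomially sub-ballistic in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an $n$-step self-avoiding walk on $\mathbb Z^d$, $d\ge3$, stays within distance $n^{1-\eta}$ of the origin with overwhelming probability, for some $\eta>0$. For $d=3,4$ the best previous bound was $n/\exp(c\log^*n)$. We also obtain power-law improvements for the correlation length and the number of bridges. The proof applies Hammond's method of nearly injective joining to the pieces of a single walk.

## 1. Introduction

Let $c_n$ be the number of $n$-step self-avoiding walks from the origin in $\mathbb Z^d$, let $\mathbb P_n$ be the uniform law on them, and let $\mu=\lim c_n^{1/n}$. The displacement is predicted to be $n^{\nu+o(1)}$, with $\nu\approx0.588$ for $d=3$ and $\nu=1/2$ for $d=4$. In these dimensions it has been open to prove even that $\nu<1$.

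**Previous results.**

- Hara and Slade [5] proved diffusive behaviour for $d\ge5$.
- Duminil-Copin and Hammond [2] proved that the displacement is $o(n)$ for all $d\ge2$.
- Arikök, Panagiotis, Pischke and Powell [1] made this quantitative. For large $n$, they bound the probability of reaching distance $vn$ by $e^{-n/T(v)}$, where $T(v)$ is a tower of exponentials of height $O(\log(1/v))$. This gives the displacement bound $n/\exp(c\log^*n)$. They also bound the average in (iii) below by $C/\log\log n$.
- On the hexagonal lattice, Krachun and Panagiotis [7] proved the bound $O(n/\log n)$, and [1] reports an announcement by OpenAI of $n^{3/4+o(1)}$. These proofs use an observable special to that lattice. For recent work on the square lattice, see [12].

Write $\|\cdot\|$ for the supremum norm and $b_k$ for the number of $k$-step bridges. Let $G_z(y)=\sum_{\gamma:0\to y}z^{|\gamma|}$, and define the correlation length by $\xi(z)^{-1}=\liminf_k -k^{-1}\log G_z(ke_1)$.

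**Theorem 1.** *For each $d\ge3$ there are positive constants $\lambda,\eta,c,C$ such that the following hold.*

*(i) For all $n\ge1$ and $0<v\le1$,*
$$\mathbb P_n\Big(\max_k\|\gamma_k\|\ge vn\Big)\le C\exp(-c\,v^{\lambda}n).$$
*In particular,*
$$\mathbb P_n\Big(\max_k\|\gamma_k\|\ge n^{1-\eta}\Big)\le Ce^{-c\sqrt n}\qquad\text{and}\qquad\mathbb E_n\|\gamma_n\|^2\le Cn^{2-2\eta}.$$

*(ii) For $0<z<1/\mu$, we have $\xi(z)\le C(1/\mu-z)^{-(1-\eta)}$.*

*(iii) For all $n\ge1$, we have $\frac1n\sum_{k\le n}b_k\mu^{-k}\le Cn^{-\eta}$.*

Our $\eta$ is very small. The proof does not cover $d=2$.

**Method.** Hammond [4] bounds the number of polygons by joining pairs of them in many ways. He translates one until it touches the other, following Madras [8], and he also varies the lengths of the two parts. This gains a power of $n$ because the resulting polygon has few places where the join could have been made. He proves this sparsity by inserting detours that can later be detected as self-intersections.

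We cut a nearly ballistic walk at four nearby times and rejoin the pieces in another order. The net effect is a pivot (compare [10]) that reverses the direction of the rest of the walk. The joins are made through small polygons, and a version of Hammond's detour argument shows that other strands rarely obstruct them. We then sum over the location of the pivot and show that the resulting map is nearly injective.

The argument also draws on Kesten's pattern insertion [6] and on the zigzag and stick-breaking operations of [2].

## 2. Reduction to an estimate on bridges

Constants $c,C>0$ depend only on $d$ and may change from line to line. Walks and polygons are self-avoiding and are counted up to translation. The *weight* of a family is $Z(\mathcal A)=\sum_{\gamma\in\mathcal A}\mu^{-|\gamma|}$. In sumsets and intersections, we identify walks and polygons with their vertex sets.

Write $x(\cdot)$ for the first coordinate. For a time interval $I=[a,b]$, of length $b-a$, let $\gamma[I]$ be the corresponding subwalk. The *increment* of $I$ is $x(\gamma_b)-x(\gamma_a)$.

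An $n$-step walk is a *bridge* if $x(\gamma_0)\le x(\gamma_t)\le x(\gamma_n)$ for all $t$. Prepending a step identifies these with the usual strict bridges of length $n+1$, so (iii) holds under either convention. A *$\pm$bridge* is a bridge or its mirror image under $x\mapsto-x$. The *height* of a bridge is $H=x(\gamma_n)-x(\gamma_0)$, and its *gap* is
$$H-\max_{t\le u}\big(x(\gamma_t)-x(\gamma_u)\big).$$

Let $p_n$ be the number of polygons of length $n$. We use these classical bounds, valid for $n\geq 1$:
$$\mu^n\le c_n\le e^{C\sqrt n}\mu^n,\qquad b_n\le\mu^{n+1},\qquad p_n\le(d-1)\mu^n,\tag{1}$$
$$p_{2n+4}\ge c\,n^{-d-3}b_n^2.\tag{2}$$
For (1), see [3] and [9, §§1.2, 3.1, 3.2]. Inequality (2) is [9, Theorem 3.2.4], written in terms of polygons.

Our main estimate is the following.

**Proposition 2.** *For $d\ge3$ there is $\varepsilon>0$ such that, for all large $N$, the bridges of length at most $N$ and gap at least $N^{1-\varepsilon}$ have total weight at most $\exp(-N^\varepsilon)$.*

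For $0<s\le1$, let $B_H(s)$ be the sum of $\mu^{-|\gamma|}e^{-s|\gamma|}$ over bridges of height $H$. By (1), $\sum_HB_H(s)\le2\mu/s$. Concatenating $k$ bridges of height $H$, each preceded by a step $e_1$, shows that $(e^{-s}B_H(s)/\mu)^k$ is bounded in $k$. Hence
$$B_H(s)\le e\mu.\tag{3}$$

**Lemma 3.** *Let $h\ge1$ be an integer. If*
$$\sum_{h\le H<2h}B_H(s)\le\frac{s}{16\mu},\tag{4}$$
*then $\sum_{H\ge y}B_H(s)\le2^{1-y/(3h)}$ for all $y\ge h$.*

*Proof.* Take an $n$-step bridge from the origin of height at least $2h$. Among pairs $t\le u$ with $x(\gamma_t)\ge h\ge x(\gamma_u)$, choose one maximizing $x(\gamma_t)-x(\gamma_u)$. Then $x$ attains its maximum over $[0,u]$ at $t$, and its minimum over $[t,n]$ at $u$. Cutting at $t$ and $u$ therefore gives three shorter $\pm$bridges. The first and last have height at least $h$.

By induction on length, every bridge of height $H\ge h$ consists of some number $k\ge1$ of $\pm$bridges with heights in $[h,2h)$, separated by $k-1$ possibly trivial $\pm$bridges of height less than $h$. Necessarily $k\ge H/(3h)$. The contribution of a given $k$ is at most $(s/(8\mu))^k(4\mu/s)^{k-1}\le2^{-k}$. ∎

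*Proof of Theorem 1, assuming Proposition 2.* Put $\delta=\varepsilon/5$. We first verify (4) for all large $h$, with $s=h^{-1-\delta}$. Let $N=\lfloor h^{1+2\delta}\rfloor$. Bridges longer than $N$ contribute at most $Cs^{-1}e^{-h^\delta}=o(s)$.

Now consider a bridge of length at most $N$ and height $H\ge h$. If its gap is less than $H/2$, cut it at the two ends of a largest drop. This gives three $\pm$bridges, each of height at least $H/2$, with total height at least $2H$. So one of them has at least twice the original ratio of height to length. Repeat the procedure with that piece.

The ratio is initially at least $h^{-2\delta}$ and never exceeds $1$, so the procedure stops within $2\delta\log_2h$ rounds. The final piece has gap at least $h^{1-2\delta}/2\ge N^{1-\varepsilon}$. Each of the other $O(\log h)$ pieces ranges over a family of weight at most $CN$. By Proposition 2, the total weight is at most $\exp(C\log^2h-N^\varepsilon)=o(s)$. This proves (4), and Lemma 3 gives
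$$\sum_{H\ge y}B_H(h^{-1-\delta})\le2^{1-y/(3h)}\qquad(y\ge h,\ h\text{ large}).\tag{5}$$

(i) If $\max_k\|\gamma_k\|\ge vn$, then the part of $\gamma$ between the extrema of some coordinate is, up to symmetry, a bridge of height at least $vn$. Provided $vn\ge h$, (1) and (5) bound the probability by
$$C\exp\big(C\sqrt n+nh^{-1-\delta}\big)\,2^{-vn/(3h)}.$$
Take $h=\lceil C'v^{-1/\delta}\rceil$ with $C'$ large, so that $h^{-\delta}\le v/10$. The bound is then at most $C\exp(C\sqrt n-vn/(10h))$.

With $\lambda=2+2/\delta$, we have $vn/h\ge c\sqrt{v^\lambda n}\,\sqrt n$. This proves the first claim when $v^\lambda n$ exceeds a large constant, and otherwise that claim is trivial. The two consequences follow with $\eta=1/(2\lambda)$.

(ii) By monotonicity it suffices to treat $z=e^{-s}/\mu$ with $s$ small. Put $h=\lceil s^{-1/(1+\delta)}\rceil$. Cutting at extrema again gives
$$G_z(ke_1)\le2\Big(\sum_nc_nz^n\Big)^2\sum_{H\ge k}B_H(s).$$
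Thus (5) gives $\xi(z)\le3h/\log2$.

(iii) By (3) and (5), $\sum_{k\le n}b_k\mu^{-k}\le e\sum_HB_H(1/n)\le Cn^{1/(1+\delta)}$. ∎

## 3. Three geometric lemmas

**Lemma 4.** *Let $f_1,\dots,f_m:[0,1]\to\mathbb R^m$ be continuous, and let $D_i=f_i(1)-f_i(0)$. Then $\sum_if_i([0,1])$ has volume at least $|\det(D_1,\dots,D_m)|$.*

*Proof.* We may assume that the $D_i$ are independent. Extend $f_i$ to $\mathbb R$ by $f_i(t+1)=f_i(t)+D_i$. The map $t\mapsto\sum_if_i(t_i)$ is a bounded continuous perturbation of an invertible linear map, so it is onto by Brouwer's theorem. Hence the translates of the sumset by the lattice $\sum_i\mathbb ZD_i$ cover $\mathbb R^m$. ∎

The next proof is Timár's cycle-space argument [11].

**Lemma 5.** *Let $X,Y\subset\mathbb Z^d$ be finite connected sets that intersect. Let $O$ be the infinite component of the complement of $X\cup Y$, and suppose that both $X$ and $Y$ have neighbours in $O$. Then there are $z,z'\in O$, equal or adjacent, with $z$ adjacent to $X$ and $z'$ adjacent to $Y$.*

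*Proof.* Suppose not. Then the edge boundary of $O$ is the disjoint union of the sets $\Pi_X$ and $\Pi_Y$ of edges ending in $X$ and in $Y$.

No unit square contains an edge from each set. Otherwise their endpoints in $O$ would have to be opposite corners, and either corner would then be adjacent to both $X$ and $Y$.

Every cycle crosses the boundary of $O$ an even number of times, so every unit square has an even number of edges in $\Pi_X$. Unit squares generate all cycles modulo $2$, so the same holds for every cycle. But $O$ and $X\cup Y$ are connected, so some cycle uses exactly one edge of $\Pi_X$ and one of $\Pi_Y$. This is a contradiction. ∎

Let $\kappa$ be the linear map that changes the signs of the first two coordinates.

**Lemma 6.** *The sphere $\{u\in\mathbb R^3:\|u\|=1\}$ has a finite cover with the following property. For each set in the cover, there are signed permutation matrices $\sigma,\tau$ and a linear map $\Phi:\mathbb R^3\times\mathbb R^3\to\mathbb R^4$ such that:*

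*(a) $\sigma^3=\tau^3=-1$ and $\sigma\tau\sigma^{-1}\tau^{-1}=\kappa$;*

*(b) the first three coordinates of $\Phi(v,w)$ are $A_1v+A_2w$, where $A_1=1-\sigma\tau\sigma^{-1}$ and $A_2=\sigma-\kappa$;*

*(c) for all $u_1,\dots,u_4$ in the set,*
$$\big|\det\big(\Phi(u_1,0),\Phi(\sigma u_3,0),\Phi(0,u_4),\Phi(0,\tau u_2)\big)\big|\ge c.$$

*Proof.* By compactness, it suffices to make the determinant nonzero when all the $u_j$ equal a given $u=(x,y,z)\ne0$. Define
$$\alpha u=(-z,-x,-y),\qquad\beta u=(z,x,-y).$$
Then $\alpha\beta u=(y,-z,-x)$ and $\beta\alpha u=(-y,-z,x)$. The matrices $\sigma=\alpha^{-1}$ and $\tau=\beta^{-1}$ satisfy (a).

Applying $\beta\alpha$ to the four vectors $A_1u,\ A_1\sigma u,\ A_2u,\ A_2\tau u$ gives
$$\beta\alpha u-\alpha u,\qquad\beta u-u,\qquad\beta u-\alpha\beta u,\qquad u-\alpha u.$$
Their span contains all differences among $u,\alpha u,\beta u,\alpha\beta u,\beta\alpha u$. It therefore contains
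$$f_1=(z,x,0),\quad f_2=(y,0,-x),\quad f_3=(0,-z,y),\quad f_4=(x,y,y+z).$$
These vectors span $\mathbb R^3$. Indeed, $\det(f_1,f_2,f_3)=-x(y^2+z^2)$. If $y=z=0$, then $f_1,f_2,f_4$ are independent. If $x=0$, then $f_1,f_2$ span the first axis, and $f_3,f_4$ span the complementary plane because $y^2+yz+z^2>0$.

The only real eigenlines of $\alpha$ and $\beta$ are spanned by $(1,1,1)$ and $(1,-1,-1)$, respectively. If $u$ lies on one of these lines, conjugate both matrices by $\mathrm{diag}(1,1,-1)$. This preserves (a) and the spanning property, and afterwards $u$ is an eigenvector of neither matrix.

Now $\mathrm{span}(u,\sigma u)\times\mathrm{span}(u,\tau u)$ has dimension four, and $(v,w)\mapsto A_1v+A_2w$ maps it onto $\mathbb R^3$. Choose the fourth coordinate of $\Phi$ to be nonzero on the kernel of this restriction. ∎

We extend $\sigma$ and $\tau$ to $\mathbb Z^d$ by letting them act as $-1$ on the remaining coordinates. Property (a) persists, so neither matrix has eigenvalue $1$. Let $\pi$ be the projection onto the first three coordinates.

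## 4. Parameters and a supply of polygons

The rest of the paper proves Proposition 2. Set
$$K=N^\varepsilon,\qquad r=\lfloor N^{0.9}\rfloor,\qquad R=64^J,\qquad D=Rr,$$
where $J$ is the largest integer for which $D\le N/K^4$.

From now on, constants do not depend on $\varepsilon$. We will need finitely many inequalities of the form $K^C\le N^c$. We fix $\varepsilon$ small enough for all of them, and then take $N$ large. In particular $R\ge N^{0.08}$.

Let $h_0=\lceil K^{22d}\rceil$. If (4) holds with $h=h_0$ and $s=h_0^{-2}$, then Lemma 3 bounds the weight in Proposition 2 by
$$e^{N/h_0^2}\,2^{1-N/(3Kh_0)}\le e^{-K},$$
and we are done for this $N$. **We therefore assume that (4) fails for these values.**

Let $\mathcal G$ be the group of $d\times d$ signed permutation matrices.

**Lemma 7.** *There are integers $K^{21}\le q\le\ell\le K^C$, a vector $y$ with $\|y\|=q$, and a family $\mathcal P$ of polygons of length $\ell$ with $Z(\mathcal P)\ge K^{-C}$, such that every $P\in\mathcal P$ has diameter at most $Cq$ and satisfies $\mathcal Gy\subset P-P$.*

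*Proof.* The failure of (4) gives
$$\sum_{m\ge h_0}b_m\mu^{-m}e^{-m/h_0^2}\ge ch_0^{-2}.$$
The terms with $m>h_0^3$ are negligible by (1). Hence $b_m\mu^{-m}\ge ch_0^{-5}$ for some $m\in[h_0,h_0^3]$. By (2), the polygons of length $2m+4$ have weight at least $K^{-C}$.

In each such polygon choose two vertices realizing its diameter. By pigeonholing, their difference is a fixed vector $y$ on a subfamily $\mathcal P_0$ of weight at least $K^{-C}$. Moreover $q=\|y\|\ge m^{1/d}-1\ge K^{21}$.

Concatenate one polygon from each family $g\mathcal P_0$, $g\in\mathcal G$, in a fixed order, as follows. A polygon has an edge $\{z,z+f\}$ in its rightmost hyperplane, and the next has an edge $\{z',z'+f'\}$ in its leftmost hyperplane, with $f,f'\in\{e_2,\dots,e_d\}$. Translate so that $z'=z+2e_1$, and delete both edges. Connect $z$ to $z'$ through $z+e_1$. Connect $z+f$ to $z'+f'$ through $z+e_1+f$, followed by $z+e_1+f+f'$ and $z+e_1+f'$ if $f\ne f'$.

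This retains all vertices and adds boundedly many edges. The factors can be recovered once the joining hyperplanes are specified, which involves at most $K^C$ choices. Finally, pigeonhole on the length of the resulting polygon. ∎

## 5. Obstructions are sparse

Put $\theta=\ell^{-d}$. Let $I$ be a time interval of a walk $\gamma$. A time $t\in I$ is *$P$-obstructed in $I$* if some image of $P$ under a lattice isometry

- is disjoint from $\gamma[I]$,
- comes within graph distance $2$ of $\gamma_t$, and
- meets $\gamma$.

Call $t$ *bad in $I$* if it is $P$-obstructed for at least $\theta|\mathcal P|$ polygons $P\in\mathcal P$. Let $\mathcal E$ be the set of walks of length at most $2N$ for which some interval of length at most $r$ has more than $\theta r$ bad times.

The next lemma is our counterpart of Hammond's bound on global join plaquettes.

**Lemma 8.** $Z(\mathcal E)\le e^{-\sqrt N}$.

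*Proof.* **Choice of scale.** Put $j_0=7^d$ and $c_0=\frac12(2d+20)^{-j_0}$. Define $m_0=\lfloor N^{c_0}\rfloor$ and $m_{j+1}=m_j^{2d+20}$, so that $m_{j_0}\le\sqrt N$. By the choice of $\varepsilon$, we may assume that $m_0$ exceeds a large constant multiple of each of $\ell$, $1/\theta$ and $1/(\theta Z(\mathcal P))$.

The cube $\Lambda_t=\gamma_t+[-3,3]^d$ is visited at fewer than $j_0$ times other than $t$. So for each $t$ there is $j<j_0$ such that
$$\gamma_{t'}\notin\Lambda_t\quad\text{whenever}\quad m_j<|t-t'|\le m_{j+1}.\tag{6}$$

Fix $I$ and $j$, and write $m=m_j$ and $M=m_{j+1}$. Let $\mathcal E'$ be the set of walks of length at most $2N$ with at least $\theta r/j_0$ bad times in $I$ satisfying (6). For each such walk, greedily select $k'=\lceil r/m^{d+1}\rceil$ of these times so that their positions are at mutual distance greater than $10m$.

Cut $\gamma[I]$ at fixed times into at most $2r/M$ pieces, each of length between $1$ and $M$. Assign each selected time to a piece containing it. Put $O=\gamma\setminus\gamma[I]$.

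**One detour.** Take a selected time $t$, its piece $\omega$, and a polygon $P$ for which $t$ is $P$-obstructed. Fix an image $\widetilde P$ witnessing this.

The sets $\omega$ and $\widetilde P$ are disjoint, and each has at least two vertices in the $2$-connected graph $\Lambda_t$. By Menger's theorem, there are two disjoint paths in $\Lambda_t$ from $\omega$ to $\widetilde P$ that meet these sets only at their ends. Call these paths *links*. By (6), their ends on $\omega$ are $\gamma_{t'}$ and $\gamma_{t''}$ for times $t'<t''$ within $m$ of $t$.

The links divide $\widetilde P$ into two arcs, at least one of which meets $O$. In $\omega$, replace the segment $\gamma[t',t'']$ by the *detour* formed by that arc and the two links. The detour has length at most $m$. The erased segment, the two links and the other arc form a *leftover polygon* of length at most $3m$. Only the links have been added, so the total length increases by at most a constant.

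**Counting.** Perform this operation at any $k=\lfloor r/m^{d+9}\rfloor$ of the selected times, using any obstructing polygon at each. By the separation of these times, the operations do not interfere. Each modified piece is self-avoiding, has its original endpoints, and has length at most $2M$. Different pieces may now intersect.

Record the two parts of $\gamma$ outside $I$, the modified pieces, and the leftover polygons in time order. By (1), the total weight of all possible records is at most
$$(Cm)^k\exp\big(C\sqrt N+Cr/\sqrt M\big).$$

Each record arises in at most $(Cm^4)^k$ ways. To see this, concatenate the recorded walks. The modified pieces meet $O$ only along detours, and every detour meets $O$. Two such visits belong to the same detour exactly when they are within distance $m$. The first visit to $O$ on each detour is therefore determined.

For each detour, specify its two ends relative to this visit, and specify the erased segment as an oriented arc of the leftover polygon. This takes at most $Cm^4$ choices. Boundedly many further choices give the lengths of the links, the position of $\gamma_t$, and the symmetry relating $\widetilde P$ to $P$. These data recover the input.

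It follows that
$$Z(\mathcal E')\binom{k'}k\big(\theta Z(\mathcal P)\big)^k\le m^{6k}\exp\big(C\sqrt N+Cr/\sqrt M\big).$$
Here $\binom{k'}k\ge m^{8k}$ and $\theta Z(\mathcal P)\ge1/m$. Also $k\ge r/\sqrt M\ge N^{0.64}$. Hence $Z(\mathcal E')\le m^{-k}e^{Ck}\le\exp(-N^{0.64})$. Summing over the $O(N^2)$ choices of $I$ and $j$ proves the lemma. ∎

## 6. Pivoting by joining

Call a walk $\gamma'$ a *pivot of $\gamma$ in $[a,b]$* if

- $0\le|\gamma'|-|\gamma|\le3\ell$,
- its first $a$ steps are those of $\gamma$, and
- its last $|\gamma|-b$ steps are the images under $\kappa$ of those of $\gamma$.

Call an interval $I$ of length $r$ *usable* if its increment is at least $r/K^2$ and the set $U$ of vertices of $\gamma$ within distance $2r$ of $\gamma[I]$ satisfies $|U|\le K^6r$.

**Lemma 9.** *For each interval $I$ of length $r$ there are integers $\nu_I(\gamma,\gamma')\ge0$, nonzero only when $\gamma'$ is a pivot of $\gamma$ in $I$, with the following properties. If $|\gamma|\le2N$, $\gamma\notin\mathcal E$ and $I$ is usable for $\gamma$, then*
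$$\sum_{\gamma'}\nu_I(\gamma,\gamma')\,\mu^{-|\gamma'|}\ge r^4K^{-C}\mu^{-|\gamma|}.\tag{7}$$
*For every $\gamma'$,*
$$\sum_\gamma\nu_I(\gamma,\gamma')\le r^4K^C.\tag{8}$$

*Proof.* We set $\nu_I(\gamma,\cdot)=0$ unless $\gamma$ satisfies the hypotheses of (7). Fix a walk that does.

**Step 1: four windows.** Let $L=\lfloor r/(C_0K^2)\rfloor$, where $C_0$ is a large even constant. First passage times give $C_0/2$ disjoint subintervals of $I$ with increment $L$. Inside each, choose a minimal interval on which $\pi\gamma$ has diameter at least $L$. That diameter is exactly $L$ and is attained by the endpoints. The projected displacement is thus $Lu$ with $\|u\|=1$.

If $C_0$ is large enough, four of these intervals, $I_1<I_2<I_3<I_4$, have vectors $u_j$ in one set of the cover from Lemma 6. Fix the corresponding $\sigma,\tau,\Phi$, and put $a_j=\gamma[I_j]$.

Since $\gamma\notin\mathcal E$, the number of $P$-obstructed times in $I_j$, averaged over $P\in\mathcal P$, is at most $3\theta r$. So at least half of the polygons give at most $24\theta r$ obstructed times in the four windows together. Fix any two such polygons $P,P'$.

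**Step 2: many translations.** We will use the isometries
$$T(\cdot)=\sigma(\cdot)+v,\qquad S(\cdot)=\tau(\cdot)+w$$
to bring $a_3$ near $a_1$, and $a_2$ near $a_4$. Their commutator is
$$TST^{-1}S^{-1}(\cdot)=\kappa(\cdot)+A_1v+A_2w.\tag{9}$$

Choose sets
$$V\subset a_1-\sigma a_3+P-P,\qquad W\subset a_4-\tau a_2+P'-P'$$
by keeping exactly one point from each nonempty fibre of $\pi$. Each $a_j$ is covered by $Cr/q$ balls of radius $q$, and the polygons have diameter at most $Cq$. Therefore
$$|V|,|W|\le Cr^2q.\tag{10}$$

We claim that $\pi V$ has at least $cq^3$ points within distance $Cq$ of each point of $\pi(a_1-\sigma a_3)$. From any vertex of $a_1$, one can follow $a_1$ forwards or backwards until the projected displacement $e$ first has norm $q$. Each of $qe_1,qe_2,qe_3$ is an average of vectors in $\pi\mathcal Gy$. By multilinearity, some $g,g'\in\mathcal G$ therefore satisfy
$$|\det(e,\pi gy,\pi g'y)|\ge q^3.$$
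Apply Lemma 4 to the projections of this subpath, of an arc of $P$ with displacement $gy$, and of an arc of $-P$ with displacement $g'y$, all linearly interpolated. The resulting sumset lies within bounded distance of the corresponding sumset of vertices. This proves the claim. The same claim holds for $W$.

Next consider
$$\Sigma=\Phi\big(\pi(a_1-\sigma a_3)\times\pi(a_4-\tau a_2)\big)\subset\mathbb R^4.$$
It has diameter at most $CL$. By Lemmas 4 and 6, its $C$-neighbourhood has volume at least $cL^4$.

Let $C_1$ be a large constant. Delete from $\Sigma$ all points whose first three coordinates lie within $C_1q$ of $\pi(\gamma-\kappa\gamma)$. The $C$-neighbourhood of the deleted points has volume $O(N^2q^3L)=o(L^4)$. So the remaining points contain a $C_1q$-separated set of size at least $c(L/q)^4$.

By the claim, each point of this separated set is within distance $Cq$ of $\Phi(\pi v,\pi w)$ for at least $cq^6$ pairs $(v,w)\in V\times W$. Here $C$ does not depend on $C_1$. For large $C_1$, these collections of pairs are disjoint, and every pair in them satisfies $A_1v+A_2w\notin\gamma-\kappa\gamma$. By (9), we obtain $\Omega\subset V\times W$ such that
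$$|\Omega|\ge cr^4q^2K^{-8},\qquad\gamma\cap TST^{-1}S^{-1}\gamma=\emptyset\quad\text{for all }(v,w)\in\Omega.\tag{11}$$

**Step 3: connectors.** Discard the at most $Cr^2$ values $v\in V$ for which $a_1$ and $Ta_3$ are within graph distance $3$. For any other $v\in V$, the connected sets
$$X=a_1-P,\qquad Y=Ta_3-P$$
intersect, by the definition of $V$.

In some coordinate, $a_1$ has extent $L$ and $Ta_3$ has extent at most $L$. Hence $X$ attains either the maximum or the minimum of that coordinate over $X\cup Y$. The same argument applies to $Y$. Thus Lemma 5 applies; fix the points $z,z'$ that it provides.

Both $P+z$ and $P+z'$ avoid $a_1\cup Ta_3$. Some $p\in P+z$ is adjacent to a vertex $\gamma_{t_1}$ with $t_1\in I_1$. Some $p''\in P+z'$ is adjacent to a vertex $T\gamma_{t_3}$ with $t_3\in I_3$. Fix these choices as functions of $v$. Then
$$\|v-\gamma_{t_1}+\sigma\gamma_{t_3}\|\le\ell.\tag{12}$$

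Discard $v$ if $t_1$ or $t_3$ is $P$-obstructed in its window. By (12), this removes at most $C\theta r\cdot r\cdot\ell^d=Cr^2$ values. Both translates of $P$ come within graph distance $2$ of $\gamma_{t_1}$ and of $T\gamma_{t_3}$. So, for every remaining $v$, both translates avoid all of $\gamma\cup T\gamma$.

Put $p'=p''$ if $p''\in P+z$, and $p'=p''+z-z'$ otherwise. We have $p'\ne p$, because $a_1$ and $Ta_3$ are at graph distance greater than $3$. Extend each of the two arcs of $P+z$ from $p$ to $p'$ to a walk from $\gamma_{t_1}$ to $T\gamma_{t_3}$, passing through $p''$. Call these *connectors* $\omega,\omega'$. Their interiors avoid $\gamma\cup T\gamma$, and their total length is $\ell+4$ or $\ell+6$.

In the same way, after discarding at most $Cr^2$ values of $w$, the polygon $P'$ gives connectors $\zeta,\zeta'$ from $\gamma_{t_4}$ to $S\gamma_{t_2}$, with $t_2\in I_2$ and $t_4\in I_4$. Their interiors avoid $\gamma\cup S\gamma$. By (10), we have discarded at most $Cr^4q$ pairs from $\Omega$.

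**Step 4: reassembly.** Form a path $\gamma'$ by reading the following table row by row.

| $i$ | Isometry $F_i$ | Piece | Next connector |
|---|---|---|---|
| 0 | identity | $F_0\gamma[0,t_1]$ | $F_0\omega$ |
| 1 | $T$ | $F_1\gamma[t_3,t_4]$ | $F_1\zeta$ |
| 2 | $TS$ | $F_2\gamma[t_2,t_3]$ | $F_3\omega'$, reversed |
| 3 | $TST^{-1}$ | $F_3\gamma[t_1,t_2]$ | $F_4\zeta'$, reversed |
| 4 | $TST^{-1}S^{-1}$ | $F_4\gamma[t_4,\lvert\gamma\rvert]$ | none |

The endpoints match, using $F_3T=F_2$ and $F_4S=F_3$. By (9), if $\gamma'$ is self-avoiding then it is a pivot of $\gamma$ in $I$.

For $i<j$, the isometry $F_i^{-1}F_j$ is a consecutive subword of $TST^{-1}S^{-1}$. If this subword contains $T^{\pm1}$, its translation part is injective in $v$ for fixed $w$. Indeed, the coefficient of $v$ is either a signed permutation or $1-\sigma\tau\sigma^{-1}$, which is invertible. Likewise, if the subword contains $S^{\pm1}$, its translation part is injective in $w$, because $1-\tau\sigma^{-1}\tau^{-1}$ is invertible.

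We now count the pairs $(v,w)$ that give a self-intersection.

*Two pieces meet.* Pieces $0$ and $4$ are disjoint by (11). The portion of $\gamma'$ between them has length at most $2r$. So an intersection of any other two pieces $i,j$ forces $F_iU\cap F_jU\ne\emptyset$. This confines the translation part of $F_i^{-1}F_j$ to a fixed set of at most $|U|^2$ points. By injectivity and (10), at most $CK^{12}r^4q$ pairs are affected.

*A connector's interior meets a piece.* Step 3 excludes the two adjacent pieces. The walks $\omega,\omega'$ do not depend on $w$, and they are placed by $F_0,F_3$. In each case, the subword relating this isometry to that of a non-adjacent piece contains $S^{\pm1}$. So for each $v$, at most $C\ell N$ values of $w$ cause an intersection.

Similarly, $\zeta,\zeta'$ do not depend on $v$. They are placed by $F_1,F_4$, and the relevant subwords contain $T^{\pm1}$. In total, at most $K^CNr^2$ pairs are affected.

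*Two connectors meet.* In this case the displacements of the pieces between them sum to a vector of norm at most $C\ell$. This sum is a linear expression in $\gamma_{t_1},\dots,\gamma_{t_4}$. The latest of the times involved appears exactly once, with a signed permutation as its coefficient. Given the other three times, it therefore has at most $C\ell^d$ possible values. By (12) and its analogue for $w$, the four times determine $(v,w)$ up to $C\ell^{2d}$ choices. So at most $K^Cr^3$ pairs are affected.

Since $q\ge K^{21}$ and $r=\lfloor N^{0.9}\rfloor$, all these losses, including those of Step 3, are $o(|\Omega|)$. At least $|\Omega|/2$ pairs therefore give pivots.

**Step 5: counting.** Let $\nu_I(\gamma,\gamma')$ be the number of successful choices $(P,P',v,w)$ that produce $\gamma'$. We have $|\gamma'|\le|\gamma|+2\ell+12$, and there are at least $|\mathcal P|^2/4$ choices of $(P,P')$. Thus (11) and $Z(\mathcal P)\ge K^{-C}$ give (7).

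Conversely, given $\gamma'$, specify $t_1,\dots,t_4$, the four connector lengths, and $\sigma,\tau$. There are at most $r^4K^C$ choices. These data split $\gamma'$ into its nine parts and give the linear parts of the $F_i$, so they determine $\gamma$. The connector endpoints then determine $v$ and $w$. Finally, each pair of connectors determines its polygon. This proves (8). ∎

## 7. Pivoting is nearly injective

Lemma 9 loses only a factor $K^C$. We now gain a power of $N$ by summing over the location of the pivot.

**Lemma 10.** *Let $Q$ be an interval of length $D$. Let $\mathcal A$ be a set of walks of length at most $2N$, each with increment at least $D/(16K)$ on $Q$. Let $\mathcal A'$ be the set of all their pivots in $Q$. Then*
$$Z(\mathcal A)\le N^{-0.01}Z(\mathcal A')+e^{-\sqrt N}.$$

*Proof.* Divide $Q$ repeatedly into $64$ equal intervals. This gives a tree of depth $J$ whose $R$ leaves have length $r$.

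Fix $\gamma\in\mathcal A$. Call a node *fast* if its increment is at least $K^{-2}$ times its length, and *full* if all its children are fast. Call a leaf *good* if it is usable and at least $J/2$ of its proper ancestors are full.

**There are at least $R/(32K)$ good leaves.** Take a real level $\rho$ strictly between the first coordinates at the two ends of $Q$. Choose a branch from the root to a leaf such that every node $[a,b]$ on it satisfies $x(\gamma_a)<\rho\le x(\gamma_b)$. We discard three sets of levels.

1. *The branch contains a node that is not fast.* At each depth, these levels are covered by intervals of total length at most $D/K^2$. So we discard measure at most $(J+1)D/K^2$.

2. *All nodes on the branch are fast, but fewer than $J/2$ of the leaf's proper ancestors are full.* Consider a random descent that chooses a fast child uniformly at each step, stopping if there is none. It reaches any given such leaf with probability at least $64^{-J}(64/63)^{J/2}$. So there are at most $R(63/64)^{J/2}$ such leaves. They account for measure at most $D(63/64)^{J/2}\le D/K^2$.

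3. *More than $K^6r$ vertices of $\gamma$ have first coordinate within $3r$ of $\rho$.* By Markov's inequality, these levels have measure at most $CN/K^6\le CD/K^2$.

Since $J=o(K)$, levels of measure at least $D/(32K)$ remain. Their leaves are good, and each leaf accounts for measure at most $r$. This proves the claim.

**Any walk $\gamma'$ can arise as a pivot at a good leaf for at most $R^{3/4}$ different leaves.** Using increments in $\gamma'$, call a non-root node *turning* if all its earlier siblings have positive increment and all its later siblings have negative increment. Each node has at most two turning children, since a sibling strictly between two turning children would have both signs.

Suppose that $\gamma'$ is a pivot of some $\gamma$ in a good leaf $I$. Consider a full ancestor of $I$, and its child containing $I$. The earlier siblings of that child keep their positive increments. The steps of the later siblings have been rotated by $\kappa$ and shifted in time by at most $3\ell$. Their increments in $\gamma'$ are therefore at most $-r/K^2+6\ell<0$. So this child is turning.

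The branch to $I$ thus contains at least $J/2$ turning nodes. Choosing first their depths and then the branch, we see that the number of such leaves is at most
$$2^J\cdot2^{J/2}\cdot64^{J/2}=R^{3/4}.$$

Now sum (7) over $\gamma\in\mathcal A\setminus\mathcal E$ and over the good leaves of $\gamma$. The two claims and (8) give
$$\frac R{32K}\,r^4K^{-C}\,Z(\mathcal A\setminus\mathcal E)\le R^{3/4}\,r^4K^C\,Z(\mathcal A').$$
Since $R^{1/4}\ge N^{0.02}$, the result follows from Lemma 8. ∎

## 8. Proof of Proposition 2

We apply pivots in pairs, so that bridges are sent to bridges. For $0\le k\le\lceil K\rceil$, let $\mathcal B_k$ be the set of bridges with
$$\text{length}\le N+6k\ell,\qquad\text{gap}\ge N/K-200kKD.$$
All these bridges have length at most $2N$ and gap at least $4g$, where $g=N/(8K)$. We must bound $Z(\mathcal B_0)$.

Let $k<\lceil K\rceil$, and let $\gamma\in\mathcal B_k$ start at the origin and have height $H$. Let $s_1$ be its last time with $x\le g$, and $s_2$ its first time with $x\ge H-g$. Then $s_1<s_2$, since otherwise the gap would be at most $2g$. The increment on $[s_1,s_2]$ is at least $2g=N/(4K)$.

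Consider the blocks $[jD,(j+1)D]$ contained in $[s_1,s_2]$. Those with increment less than $D/(16K)$ contribute at most $N/(8K)$ in total, and the two incomplete end blocks contribute at most $2D$. So at least $N/(10KD)$ blocks have increment at least $D/(16K)$. Two of them, $Q_1$ before $Q_2$, lie in a common interval of length at most $30KD$. Fix such a pair for each $\gamma$. Overall there are at most $K^C$ possible pairs.

Pivot first in $Q_2$ and then in $Q_1$. We check that every resulting walk lies in $\mathcal B_{k+1}$.

Since $\kappa^2=1$, the two pivots replace the stretch from $\min Q_1$ to $\max Q_2$ by one of length at most $31KD$. They translate the remainder by a vector of norm at most $61KD=o(g)$. The part before the stretch has first coordinate in $[0,H-g]$. The stretch starts at a level in $[g-1,H-g]$. The remainder, before translation, has first coordinate in $[g,H]$. Hence the result is still a bridge.

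Its height changes by at most $61KD$, and its largest drop increases by at most $122KD$. Its length increases by at most $6\ell$. So it belongs to $\mathcal B_{k+1}$.

The first pivot does not change the increment on $Q_1$. We may therefore apply Lemma 10 twice and sum over the pairs $(Q_1,Q_2)$:
$$Z(\mathcal B_k)\le K^C\Big(N^{-0.02}Z(\mathcal B_{k+1})+2e^{-\sqrt N}\Big)\le\tfrac13Z(\mathcal B_{k+1})+Ne^{-\sqrt N}.$$
By (1), $Z(\mathcal B_{\lceil K\rceil})\le\mu(2N+1)$. Iterating gives
$$Z(\mathcal B_0)\le3^{-K}\mu(2N+1)+2Ne^{-\sqrt N}\le e^{-K}.$$
This proves Proposition 2, and with it Theorem 1. ∎

## References

1. E. Arikök, C. Panagiotis, N. Pischke and T. Powell, *Quantitative sub-ballisticity of self-avoiding walk on $\mathbb Z^d$*, arXiv:2610.40520.
2. H. Duminil-Copin and A. Hammond, *Self-avoiding walk is sub-ballistic*, Comm. Math. Phys. 324 (2013), 401–423.
3. J. M. Hammersley and D. J. A. Welsh, *Further results on the rate of convergence to the connective constant of the hypercubical lattice*, Quart. J. Math. 13 (1962), 108–110.
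4. A. Hammond, *An upper bound on the number of self-avoiding polygons via joining*, Ann. Probab. 46 (2018); arXiv:1808.09032.
5. T. Hara and G. Slade, *Self-avoiding walk in five or more dimensions. I. The critical behaviour*, Comm. Math. Phys. 147 (1992), 101–136.
6. H. Kesten, *On the number of self-avoiding walks*, J. Math. Phys. 4 (1963), 960–969.
7. D. Krachun and C. Panagiotis, *Quantitative sub-ballisticity of self-avoiding walk on the hexagonal lattice*, Ann. Probab. 54 (2026), 1109–1125.
8. N. Madras, *A rigorous bound on the critical exponent for the number of lattice trees, animals, and polygons*, J. Stat. Phys. 78 (1995), 681–699.
9. N. Madras and G. Slade, *The Self-Avoiding Walk*, Birkhäuser, 1993.
10. N. Madras and A. D. Sokal, *The pivot algorithm: a highly efficient Monte Carlo method for the self-avoiding walk*, J. Stat. Phys. 50 (1988), 109–186.
11. Á. Timár, *Boundary-connectivity via graph theory*, Proc. Amer. Math. Soc. 141 (2013), 475–480.
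12. *Counting and displacement of square-lattice self-avoiding walks*, arXiv:2612.12470.
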